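\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{a4wide}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}

\newcommand{\DD}{{\mathbb D}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\renewcommand{\phi}{\varphi}

\begin{document}

\title{Schwarz lemma for $\CC$-convex domains}
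\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe all extremals in the Schwarz Lemma, at any base point, for an arbitrary $\CC$-convex domain. In particular, the Lempert theorem holds for every $\CC$-convex domain, bounded or not, with no assumption on the boundary. We also show that a $\CC$-convex domain containing no complex line can be exhausted by strongly linearly convex domains. This answers questions of Znamenskii and Aizenberg. The main tool is a separation theorem for modules over the disc algebra.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $p$ be the Poincar\'e distance of the unit disc $\DD$ and let $\TT=\partial\DD$. The \emph{Lempert function} and the \emph{Carath\'eodory pseudodistance} of a domain $D\subset\CC^n$ are
\begin{align*}
\tilde k_D(w,z)&:=\inf\{p(0,\sigma): f\in\OO(\DD,D),\ f(0)=w,\ f(\sigma)=z\},\\
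c_D(w,z)&:=\sup\{p(F(w),F(z)):F\in\OO(D,\DD)\}.
\end{align*}
Their infinitesimal versions are the Kobayashi--Royden pseudometric $\kappa_D$ and the Carath\'eodory--Reiffen pseudometric $\gamma_D$ (see \cite{JP}). One always has $c_D\le\tilde k_D$ and $\gamma_D\le\kappa_D$. A mapping $f\in\OO(\DD,D)$ is a \emph{complex geodesic} if $F\circ f=\id_\DD$ for some $F\in\OO(D,\DD)$.

L.~Lempert \cite{Lem1,Lem2} proved that $c_D=\tilde k_D$ when $D$ is convex or strongly linearly convex. Here a bounded smooth domain is \emph{strongly linearly convex} if the real Hessian of its defining function is positive definite on every complex tangent space of the boundary. Convex domains, and strongly linearly convex ones for $n\ge2$, are \emph{$\CC$-convex}: their non-empty intersections with complex lines are connected and simply connected. S.~V.~Znamenskii asked whether the Lempert theorem holds for all bounded $\CC$-convex domains (\cite[Problem $4'$]{Zna}). A related question, going back to L.~A.~Aizenberg, is whether all such domains can be exhausted by smooth $\CC$-convex ones (\cite[Problem 2]{Zna}, \cite[Remark 2.5.20]{APS}).

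Both questions have been answered under regularity assumptions: for $C^2$ boundaries by Jacquet \cite{Jac}, for $C^{1,\alpha}$ boundaries with $\alpha>1/2$ by Edigarian \cite{Edi1}, and for $C^1$ boundaries whose normal has modulus of continuity $o(\sqrt t)$ by Gupta \cite{Gup}. The general case is listed as open in \cite{NZ}. Non-smooth, non-convex examples have been treated by computations special to them. These include the symmetrized bidisc \cite{AY,Cos}, the pentablock and the hexablock \cite{Edi2}, and the \emph{tetrablock}
\begin{equation}\label{eq:E}
\EE=\{z\in\CC^3:1-z_1\lambda-z_2\mu+z_3\lambda\mu\ne0\text{ for all }\lambda,\mu\in\bar\DD\}.
\end{equation}
The Schwarz Lemma at the origin of $\EE$ was found in \cite{AWY}, and all its extremals were determined by Edigarian and Zwonek \cite{EZ}. Later it was shown that $c_\EE=\tilde k_\EE$ (see \cite{EKZ}, and \cite[Theorem 6.1]{KZ} for the resulting forms of geodesics) and that $\EE$ is $\CC$-convex \cite{Zwo}.

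We solve the extremal problem of \cite{EZ} for every $\CC$-convex domain and every base point. After a translation the base point is the origin. Write $\xi\cdot z=\sum\xi_jz_j$, and for a domain $D\ni0$ let
\[
D^*:=\{\xi\in\CC^n:\xi\cdot z\ne1\text{ for all }z\in D\}
\]
be its dual complement, a compact set. Let $\cH(D)$ be the set of bounded holomorphic mappings $h:\DD\to\CC^n$ with $\bar\zeta h(\zeta)\in D^*$ for almost all $\zeta\in\TT$.

\begin{thm}\label{thm:main}
Let $D\subset\CC^n$ be a $\CC$-convex domain with $0\in D$.

{\rm(a)} For $h\in\cH(D)$ and $z\in D$ the equation $h(\lambda)\cdot z=\lambda$ has exactly one solution $\lambda=F_h(z)$ in $\DD$. The function $F_h$ is holomorphic, and
\[
\tilde k_D(0,z)=\max_{h\in\cH(D)}p(0,F_h(z)),\qquad
\kappa_D(0;v)=\max_{h\in\cH(D)}|F_h'(0)v|=\max_{h\in\cH(D)}|h(0)\cdot v|.
\]

{\rm(b)} For $f\in\OO(\DD,D)$ with $f(0)=0$ the following are equivalent:
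\begin{enumerate}
\item $\kappa_D(0;f'(0))=1$, or $\tilde k_D(0,f(\sigma))=p(0,\sigma)$ for some $\sigma\in\DD\setminus\{0\}$;
\item $f$ is a complex geodesic;
\item there is an $h\in\cH(D)$ such that $h(\lambda)\cdot f(\lambda)=\lambda$ for all $\lambda\in\DD$.
\end{enumerate}
\end{thm}

Part (a), applied to the translates of $D$, answers Znamenskii's question.

\begin{corollary}\label{cor:lempert}
On every $\CC$-convex domain $D$ we have $c_D=\tilde k_D$ and $\gamma_D=\kappa_D$.
\end{corollary}

The proof does not approximate $D$ by smooth domains. However, the same method also solves the approximation problem.

\begin{thm}\label{thm:exh}
Let $D\subset\CC^n$, $n\ge2$, be a $\CC$-convex domain containing no complex line (for instance, a bounded one). Then $D=\bigcup_jD_j$, where $D_1\Subset D_2\Subset\dots$ are strongly linearly convex domains with real analytic boundaries.
\end{thm}

On the way we show that all Kobayashi balls of a $\CC$-convex domain are $\CC$-convex (Corollary~\ref{cor:balls}). In \cite{NZ} this was proved for domains having an exhaustion as above.

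For convex domains the dual mapping $h$ can be obtained from the Hahn--Banach theorem, as was done by Royden and Wong (see \cite{JP}). Our substitute is Theorem~\ref{thm:sep}. A scalar Riemann--Hilbert problem lets us join two analytic discs inside the ruled surface which they span, and this replaces convex combinations. A topological argument then gives one Taylor coefficient of $h$ at a time, as in the Schur algorithm. Section~\ref{sec:E} returns to the tetrablock.

We shall often use the classical fact that a $\CC$-convex domain $D$ is \emph{linearly convex}: every point outside $D$ lies on a complex hyperplane disjoint from $D$ (\cite[Theorem 2.3.9]{APS}).

\section{A nonlinear Riemann--Hilbert problem}

Let $\cA=\OO(\DD)\cap C(\bar\DD)$ be the disc algebra. The next lemma belongs to the theory developed by Shnirelman \cite{Shn}, Forstneri\v c \cite{For}, S\l odkowski \cite{Slo} and Wegert \cite{Weg}; see also \cite{Whi} for smooth linearly convex fibres in higher dimensions. We prove the version with parameters that we need.

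\begin{lemma}\label{lem:RH}
Let $X$ be a compact metric space and let $\Gamma(x,\zeta,s)=s+\beta(x,\zeta,s)$. Assume that the complex function $\beta$ and its derivative $\beta_s$ are continuous on $X\times\TT\times[-\infty,\infty]$, that $\beta_s=0$ for $s=\pm\infty$, and that every curve $\Gamma(x,\zeta,\cdot):\RR\to\CC$ is injective with $\Gamma_s\ne0$. Then for any $\eps,R>0$ there is a continuous mapping $X\times[0,1]\ni(x,t)\mapsto w_{x,t}\in\cA$ such that for $\zeta\in\TT$
\[
\dist\big(w_{x,t}(\zeta),\Gamma(x,\zeta,\RR)\big)<\eps,\qquad \re w_{x,0}(\zeta)<-R,\qquad \re w_{x,1}(\zeta)>R.
\]
\end{lemma}

\begin{proof}
\emph{Step 1. Smoothing.} Write $\zeta=e^{i\vartheta}$. Since $\beta$ is bounded and $\beta_s\to0$ at $\pm\infty$, compactness gives a $c>0$ with $|\Gamma(x,\zeta,s_1)-\Gamma(x,\zeta,s_2)|\ge c|s_1-s_2|$. Hence the assumptions survive uniformly small changes of $\beta$ and $\beta_s$. After a cut-off and a mollification we may assume that $\beta$ is smooth in $(\vartheta,s)$, with all derivatives jointly continuous, and that $\beta_s=0$ for $|s|\ge R_0$. For such $\Gamma$ we shall find $w_{x,t}$ with boundary values exactly on the curves. Write $\Gamma_s=e^{\mu+i\alpha}$, where $\mu,\alpha$ are real, continuous and vanish for $s\le-R_0$. They are bounded together with each of their derivatives.

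\emph{Step 2. An a priori estimate.} Let $W$ be the real Sobolev space $W^{1,2}(\TT)$. We claim that there is a constant $K$ such that
\begin{equation}\label{eq:apriori}
x\in X,\quad s\in W,\quad w:=\Gamma(x,\cdot,s(\cdot))\in\cA\quad\Longrightarrow\quad\|s'\|_{L^2}\le K.
\end{equation}
Put $m=1+\sup|\beta|$ and $\psi(u)=\tanh(u/2m)$. On the strip $|\im u|\le m$ the function $\psi$ is injective and $|\psi|<1$. Each curve $\psi\circ\Gamma(x,\zeta,\cdot)$ extends to a Jordan arc from $-1$ to $1$, and $\Gamma_s^{-2}$ is a continuous function on this arc. By Walsh's theorem, continuous functions on a Jordan arc are uniform limits of polynomials. Use a partition of unity on $X\times\TT$, and then replace the coefficients by their Fej\'er means in $\zeta$. This gives a finite sum
\[
g(x,\zeta,u)=\sum_{|j|\le l}\ \sum_{k=0}^{l}g_{jk}(x)\zeta^j\psi(u)^k,\qquad g_{jk}\in C(X),
\]
such that $|g(x,\zeta,\Gamma)\Gamma_s^2-1|\le1/2$ on $X\times\TT\times\RR$.

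Let $w$ be as in \eqref{eq:apriori}. Then $w'\in H^2$, and $|\im w|\le m$ on $\bar\DD$. Put $\Phi(\lambda)=-g(x,\lambda,w(\lambda))\lambda^2w'(\lambda)^2$. Since $\lambda^l\Phi\in H^1$, the means of $\Phi$ over $\TT$ and over $\frac12\TT$ are equal. The second one is bounded independently of $x$ and $s$, because $|\im w|\le m$ gives a bound for $w'$ on $\frac12\TT$. On the other hand, almost everywhere on $\TT$,
\[
\re\Phi=\re\big(g\,(\Gamma_\vartheta+\Gamma_ss')^2\big)\ge\tfrac12|s'|^2-C|s'|-C
\]
with $C$ independent of $x$ and $s$. This proves \eqref{eq:apriori}.

\emph{Step 3. A flow.} The space $W\subset C(\TT)$ is a Banach algebra, harmonic conjugation $u\mapsto\tilde u$ is bounded on it, and $u+i\tilde u\in\cA$ for $u\in W$. For $s\in W$ put
\[
V_x(s)=\exp(-\mu-\tilde\alpha)\in W,\quad\text{where }\mu=\mu(x,\cdot,s(\cdot)),\ \alpha=\alpha(x,\cdot,s(\cdot)).
\]
The mapping $V$ is jointly continuous. On the set $\{\|s'\|_{L^2}\le K+1\}$ it is bounded and Lipschitz in $s$, and $V_x(s)\ge c_1>0$ pointwise on $\TT$, all uniformly in $x$. Moreover,
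\begin{equation}\label{eq:tangent}
\Gamma_s(x,\cdot,s)\,V_x(s)=e^{i(\alpha+i\tilde\alpha)}\in\cA.
\end{equation}
Write $\beta(x,\cdot,-R_0)=a+ib$ with $a,b$ real, and put $s_0=-a-\tilde b-R_1$. If the constant $R_1$ is large, then $s_0<-R_0$, and $\Gamma(x,\cdot,s_0)=i(b+i\tilde b)-R_1$ belongs to $\cA$ and has real part less than $-R$.

Solve $ds_\tau/d\tau=V_x(s_\tau)$ in $W$ starting from $s_0$. By \eqref{eq:tangent} the function $\Gamma(x,\cdot,s_\tau)$ stays in $\cA$, so $\|s_\tau'\|_{L^2}\le K$. Therefore the solution exists for all $\tau\ge0$, depends continuously on $(x,\tau)$, and satisfies $s_\tau\ge s_0+c_1\tau$. Take $w_{x,t}=\Gamma(x,\cdot,s_{t\tau_1})$ with $\tau_1$ large.
\end{proof}

\section{Analytic discs and a separation theorem}\label{sec:sep}

In this section $D\ni0$ is a $\CC$-convex domain in $\CC^n$.

\subsection{Joining points and discs}

\begin{lemma}\label{lem:arcs}
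There are a ball $B=\{|z|<r\}\Subset D$ and a continuous mapping $D\times D\ni(z,w)\mapsto g_{z,w}\in C^2([0,1],\CC)$ with the following properties. Each $g=g_{z,w}$ is injective, $g'\ne0$, $g(0)=0$, $g(1)=1$, and $z+g(t)(w-z)\in D$ for all $t$. If $z,w\in B$, then $g(t)\equiv t$.
\end{lemma}

\begin{proof}
The domain $\Omega_{z,w}=\{u\in\CC:z+u(w-z)\in D\}$ is simply connected and contains $0$ and $1$. So there are a unique $\rho\in(1,\infty]$ and a unique conformal mapping $\phi_{z,w}$ of $\{|u|<\rho\}$ onto $\Omega_{z,w}$ fixing $0$ and $1$.

Let $(z_j,w_j)\to(z,w)$. Every compact subset of $\Omega_{z,w}$ lies in $\Omega_{z_j,w_j}$ for large $j$. If $u\notin\Omega_{z,w}$, take an affine function $\ell$ without zeros in $D$ which vanishes at $z+u(w-z)$. The points $\ell(z_j)/(\ell(z_j)-\ell(w_j))$ lie outside $\Omega_{z_j,w_j}$ and tend to $u$. Thus, if $\Omega_{z,w}\ne\CC$, the Carath\'eodory kernel theorem shows that $\phi_{z_j,w_j}\to\phi_{z,w}$ uniformly near $[0,1]$. If $\Omega_{z,w}=\CC$, the same is true. Indeed, then $\rho_j\to\infty$ by the Schwarz Lemma, univalent functions fixing $0$ and $1$ form a normal family, and the only entire one is the identity.

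Since $\phi_{0,0}=\id$, we may choose $r$ so that $\{|z|\le10r\}\subset D$, and so that $\re\phi_{z,w}'>0$ and $|\phi_{z,w}|\le2$ on $[0,1]$ whenever $z,w\in2B$. Put $g_{z,w}(t)=\chi t+(1-\chi)\phi_{z,w}(t)$, where $\chi=\chi(z,w)\in[0,1]$ is continuous, equal to $1$ on $B\times B$ and supported in $2B\times2B$.
\end{proof}

In particular, $D$ is contractible. It follows that
\begin{equation}\label{eq:max}
f\in\cA^n,\quad f(\TT)\subset D\quad\Longrightarrow\quad f(\bar\DD)\subset D.
\end{equation}
Indeed, if $\ell$ is an affine function without zeros in $D$, then $\ell\circ f$ has winding number zero on $\TT$, so it has no zeros in $\DD$.

Fix a set $I\subset\TT$ which is empty or a closed arc. For Theorem~\ref{thm:main} only $I=\varnothing$ is needed. Put $D_\zeta=B$ for $\zeta\in I$ and $D_\zeta=D$ for $\zeta\in\TT\setminus I$. Define
\[
\cC_\zeta=\{a(1,z):a\in\CC\setminus\{0\},\ z\in D_\zeta\},\qquad
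\cP=\{P\in\cA^{n+1}:P(\zeta)\in\cC_\zeta\text{ for all }\zeta\in\TT\}.
\]
The set $\{(\zeta,Z):Z\in\cC_\zeta\}$ is open in $\TT\times\CC^{n+1}$, so $\cP$ is open. We write $P=(P_0,\hat P)\in\cA\times\cA^n$. The \emph{degree} of $P\in\cP$ is the number of zeros of $P_0$ in $\DD$; it is locally constant. We call $P$ \emph{normalized} if $P_0(1)=1$.

\begin{lemma}\label{lem:join}
Let $X$ be a compact metric space and let $d\ge0$. Call a continuous mapping from a subset of $X$ into the set of normalized elements of $\cP$ of degree $d$ a \emph{family}.

{\rm(a)} If $P,Q$ are families on $X$, then there are continuous $a,b:X\times[0,1]\to\cA$ such that $aP+bQ$ is a family for each $t\in[0,1]$, $(a,b)=(1,0)$ for $t=0$, and $(a,b)=(0,1)$ for $t=1$.

{\rm(b)} Let $M_x$, $x\in X$, be $\cA$-submodules of $\cA^{n+1}$. If near every point of $X$ there is a family whose value at each $x$ lies in $M_x$, then there is such a family on all of $X$.
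\end{lemma}

\begin{proof}
(a) The function $P_0/Q_0$ has winding number zero and equals $1$ at $\zeta=1$. Hence it has a continuous logarithm $\beta^1$ on $X\times\TT$. The function
\[
\frac{g_{z,w}(t)}{t}\cdot\frac{1-t}{1-g_{z,w}(t)}
\]
has no zeros on the contractible set $D\times D\times[0,1]$, and it is continuous there together with its $t$-derivative. Let $\beta^2(z,w,t)$ be its logarithm. Given $(x,\zeta,s)$, put $z=\hat P/P_0$ and $w=\hat Q/Q_0$ (evaluated at $(x,\zeta)$), $t=e^s/(1+e^s)$, $g=g_{z,w}(t)$ and
\[
\Gamma(x,\zeta,s)=s+\beta^1(x,\zeta)+\beta^2(z,w,t).
\]
Then
\[
e^\Gamma=\frac{P_0}{Q_0}\,\frac g{1-g},\qquad P+e^\Gamma Q=\frac{P_0}{1-g}\big(1,z+g(w-z)\big)\in\cC_\zeta.
\]
By the first formula $\Gamma$ satisfies the assumptions of Lemma~\ref{lem:RH}. By the second one, the open set $\{(x,\zeta,[a:b]):aP+bQ\in\cC_\zeta\}\subset X\times\TT\times\PP^1$ contains the compact set of all points $(x,\zeta,[1:e^\Gamma])$, $s\in[-\infty,\infty]$. Take $w_{x,t}$ from Lemma~\ref{lem:RH} with $\eps$ small and $R$ large, and let $(a,b)$ run successively through the four paths
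\[
(1,te^{w_{x,0}}),\qquad(1,e^{w_{x,t}}),\qquad(1-t,e^{w_{x,1}}),\qquad(0,e^{(1-t)w_{x,1}}),\qquad 0\le t\le1.
\]
Then $aP+bQ$ stays in $\cP$, and so its degree stays equal to $d$. Finally divide $(a,b)$ by the non-zero value of $a+b$ at $\zeta=1$.

(b) By induction it suffices to glue two such families $P,Q$, given on open sets $U,V$, to one on a given compact set $Z\subset U\cup V$. Take a continuous $\chi:Z\to[0,1]$ such that $\chi$ is supported in $V$ and $1-\chi$ in $U$. Apply (a) on the closure $Y\subset U\cap V$ of $\{0<\chi<1\}$. Use $P$ where $\chi=0$, use $Q$ where $\chi=1$, and use $aP+bQ$ with $t=\chi(x)$ on $Y$.
\end{proof}

Let $\cF=\{f\in\cA^n:(1,f)\in\cP\}$. Any $P\in\cP$ of degree $0$ gives $\hat P/P_0\in\cF$. So by Lemma~\ref{lem:join}(a) any $f_0,f_1\in\cF$ are joined in $\cF$ by a path
\begin{equation}\label{eq:path}
f_t=f_0+u_t(f_1-f_0),\qquad u_t\in\cA,\quad u_0=0,\quad u_1=1,
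\end{equation}
where $u_t=b/(a+b)$ is continuous in $t$. This also holds with parameters in $X$.

\begin{lemma}\label{lem:values}
The sets $\{f(\sigma):f\in\cF\}$ for $\sigma\in\DD$, and $\{f(\sigma):f\in\cF,\ f(0)=0\}$ for $\sigma\in\DD\setminus\{0\}$, are $\CC$-convex domains.
\end{lemma}

\begin{proof}
Let $G$ be one of these sets. In the first case put $M=\cA^{n+1}$ and $e=1$. In the second put $M=\{P:\hat P(0)=0\}$ and $e(\lambda)=\lambda/\sigma$. The discs $f+e\,(z-f(\sigma))$ show that $G$ is open, and that a disc through $z\in G$ can locally be chosen continuously in $z$.

Let $L$ be a complex line and let $\phi:X\to G\cap L$ be continuous. Apply Lemma~\ref{lem:join}(b) with $d=0$ and $M_x=\{P\in M:\hat P(\sigma)=P_0(\sigma)\phi(x)\}$. We get discs $f_x\in\cF$, continuous in $x$, with $(1,f_x)\in M$ and $f_x(\sigma)=\phi(x)$. Now \eqref{eq:path} shows that any two mappings $X\to G\cap L$ are homotopic in $G\cap L$. Take for $X$ a point and a circle.
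\end{proof}

\subsection{The separation theorem}
By a \emph{lattice} we mean a module $M=T\cA^{n+1}$, where $T$ is a square polynomial matrix which is invertible at each point of $\TT$. Note that $(\det T,0,\dots,0)\in M\cap\cP$. Let $d(M)$ be the least degree of an element of $M\cap\cP$, and call the elements of this degree \emph{minimal}.

\begin{thm}\label{thm:sep}
Let $P$ be a minimal element of a lattice $M$. Then there is an $\cA$-linear mapping $\Lambda:M\to H^\infty(\DD)$ such that $\Lambda(P)=1$ and $\Lambda(Q)$ has no zeros in $\DD$ for any minimal $Q$.

If $M=\cA^{n+1}$ and $\xi\in\CC^{n+1}$ satisfies $\xi\cdot Q(0)\ne0$ for all minimal $Q$, then we may require that $\Lambda(E)(0)=(\xi\cdot E(0))/(\xi\cdot P(0))$ for all $E\in M$.
\end{thm}

\begin{proof}
\emph{Step 1. One hyperplane.} Define $\pi:M\to\CC^{n+1}$ by $\pi(Ty)=y(0)$. This is a continuous surjection with kernel $\lambda M$. It does not vanish at a minimal element, since division by $\lambda$ would lower the degree. For $[\xi]\in\PP^n$ put
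\[
M^\xi=\{Q\in M:\xi\cdot\pi(Q)=0\}.
\]
This is a lattice: it equals $TT'\operatorname{diag}(\lambda,1,\dots,1)\cA^{n+1}$ for a constant invertible matrix $T'$. It contains $\lambda M$ and has codimension one in $M$. Hence $d(M)\le d(M^\xi)\le d(M)+1$.

We claim that $d(M^\xi)=d(M)+1$ for some $\xi$. The argument is modelled on the topological proof that $\CC$-convex domains are linearly convex (cf.\ \cite{APS}). Suppose that every $M^\xi$ contains an element $Q\in\cP$ of degree $d(M)$. Choose $E\in M$ with $\xi\cdot\pi(E)\ne0$. For $[\eta]$ near $[\xi]$ the element
\[
Q-\frac{\eta\cdot\pi(Q)}{\eta\cdot\pi(E)}E
\]
lies in $M^\eta\cap\cP$, has degree $d(M)$ and can be normalized. By Lemma~\ref{lem:join}(b) there is a continuous choice of $Q_{[\xi]}\in M^\xi\cap\cP$ of degree $d(M)$ over the whole of $\PP^n$. Put $Y(\xi)=\overline{\pi(Q_{[\xi]})}/|\pi(Q_{[\xi]})|$ for $|\xi|=1$. Since $Y(\xi)\perp\xi$, this self-map of $S^{2n+1}$ is homotopic to the identity. But it factors through $\PP^n$, so its degree is zero. This contradiction proves the claim.

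\emph{Step 2. A formal solution.} Put $d=d(M)$. Iterating Step 1 we get lattices $M=M_0\supset M_1\supset\dots$ with
\[
\lambda M_k\subset M_{k+1},\qquad\dim M_k/M_{k+1}=1,\qquad d(M_k)=d+k.
\]
In the situation of the last assertion of the theorem we take $M_1=\{E:\xi\cdot E(0)=0\}$.

Let $Q$ be any minimal element of $M$. Then $\lambda^kQ\in M_k\setminus M_{k+1}$, because its degree is $d+k$. Hence for each $E\in M$ there is a unique formal power series $\Lambda_Q(E)$ such that for all $k$ and all $\phi\in\cA$
\begin{equation}\label{eq:formal}
E-\phi Q\in M_k\iff\phi\equiv\Lambda_Q(E)\pmod{\lambda^k}.
\end{equation}
It follows from \eqref{eq:formal} that $\Lambda_Q$ is $\cA$-linear, that $\Lambda_Q(Q)=1$, and that
\begin{equation}\label{eq:inverse}
\Lambda_P(Q)\,\Lambda_Q(P)=1.
\end{equation}

\emph{Step 3. Convergence.} Fix $Q$ and $E$ as above. Choose $\eps>0$ such that $Q(\zeta)+uE(\zeta)\in\cC_\zeta$ for $\zeta\in\TT$ and $|u|\le\eps$. By the Carath\'eodory--Fej\'er theorem, the first $k$ coefficients of $\Lambda_Q(E)$ are those of a function $\phi_k=c_kb_k$, where $c_k\in\CC$ and $b_k$ is a Blaschke product of degree at most $k-1$.

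Suppose that $|c_k|\ge1/\eps$. Then $\phi_kQ-tE\in\cP$ for all $t\in[0,1]$. So $\phi_kQ-E$ is an element of $M_k\cap\cP$ of degree at most $d+k-1$, which is impossible. Thus $|\phi_k|<1/\eps$ for all $k$. By Montel's theorem $\Lambda_Q(E)$ is the Taylor series of a bounded holomorphic function on $\DD$.

Put $\Lambda=\Lambda_P$. Both factors in \eqref{eq:inverse} are holomorphic on $\DD$, so $\Lambda(Q)$ has no zeros. The last assertion is \eqref{eq:formal} for $k=1$.
\end{proof}

\section{Description of complex geodesics in $\CC$-convex domains}

In this section $I=\varnothing$, so by \eqref{eq:max} we have $\cF=\{f\in\cA^n:f(\bar\DD)\subset D\}$. Let $\cF_0=\{f\in\cF:f(0)=0\}$. A disc with relatively compact image is never extremal, so for $\sigma\in\DD\setminus\{0\}$
\begin{equation}\label{eq:balls}
\begin{aligned}
\{f(\sigma):f\in\cF_0\}&=\{z\in D:\tilde k_D(0,z)<p(0,\sigma)\},\\
\{f'(0):f\in\cF_0\}&=\{v\in\CC^n:\kappa_D(0;v)<1\}.
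\end{aligned}
\end{equation}
Since $D$ is contractible, $\log(1-\xi\cdot z)$ has a continuous branch on $D^*\times D$ which vanishes for $z=0$. We use this branch below.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Step 1. The functions $F_h$.} Let $h\in\cH(D)$, and let $a_k(z)$, $k\in\mathbb Z$, be the Fourier coefficients of $\zeta\mapsto\log(1-\bar\zeta h(\zeta)\cdot z)$. They are holomorphic on $D$ and locally bounded, uniformly in $k$. Put $F=-a_{-1}$ and $g(\lambda,z)=\sum_{k\ge0}a_k(z)\lambda^k$.

For small $z$ Rouch\'e's theorem gives $\lambda-h(\lambda)\cdot z=(\lambda-\lambda_0)e^{g_0(\lambda)}$ with $\lambda_0\in\DD$ and $g_0\in H^\infty$ small. The above logarithm then equals $\log(1-\lambda_0\bar\zeta)+g_0(\zeta)$. Comparing Fourier coefficients we get, for small $z$,
\[
F(z)^k=-ka_{-k}(z)\quad(k\ge1),\qquad\lambda-h(\lambda)\cdot z=(\lambda-F(z))e^{g(\lambda,z)}.
\]
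By the identity principle both formulas hold for all $z\in D$. Letting $k\to\infty$ in the first one we get $|F|\le1$. Since $F(0)=0$, we have $F\in\OO(D,\DD)$. By the second formula, $F_h(z):=F(z)$ is the only solution of $h(\lambda)\cdot z=\lambda$. Differentiating $F(z)=h(F(z))\cdot z$ gives $F_h'(0)v=h(0)\cdot v$.

\emph{Step 2. Construction of $h$.} Let $\sigma\in\DD$ and $v\in\CC^n$. Assume that no disc in $\cF_0$ has the form $\lambda g(\lambda)$ with $g(\sigma)=v$. We claim that
\begin{equation}\label{eq:claim}
h(\sigma)\cdot v=1\quad\text{for some }h\in\cH(D).
\end{equation}
Consider
\[
M=\{(a,\lambda g):a\in\cA,\ g\in\cA^n,\ g(\sigma)=a(\sigma)v\}.
\]
It is the range of the mapping $(a,y)\mapsto(a,\lambda av+\lambda(\lambda-\sigma)y)$, so it is a lattice. By assumption $M\cap\cP$ has no element of degree $0$. Hence all the elements $(\lambda-\sigma)(1,f)$, $f\in\cF_0$, are minimal.

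Let $e_0,\dots,e_n$ be the standard basis of $\CC^{n+1}$. Apply Theorem~\ref{thm:sep} with $P=(\lambda-\sigma)e_0$ and put $h_j=-\Lambda(\lambda(\lambda-\sigma)e_j)$, $j=1,\dots,n$. By linearity
\[
\lambda(\lambda-\sigma)\Lambda(Q)=\lambda Q_0-h\cdot\hat Q,\qquad Q\in M.
\]
For $Q=(1,\lambda v)$ this gives $h(\sigma)\cdot v=1$. For $Q=(\lambda-\sigma)(1,f)$ with $f\in\cF_0$ it gives $\lambda-h(\lambda)\cdot f(\lambda)=\lambda\Lambda(Q)(\lambda)\ne0$ for $\lambda\ne0$.

By \eqref{eq:balls}, the affine function $z\mapsto\lambda-h(\lambda)\cdot z$ therefore has no zeros in $\{\tilde k_D(0,\cdot)<p(0,\lambda)\}$. These domains increase to $D$ as $|\lambda|\to1$. If $h$ has a radial limit at $\zeta\in\TT$, then by Hurwitz's theorem $\zeta-h(\zeta)\cdot z\ne0$ on $D$. Thus $h\in\cH(D)$ and \eqref{eq:claim} is proved.

\emph{Step 3. Conclusion.} By Step 1 the inequalities ``$\ge$'' in (a) hold for every $h$. If the left-hand side is zero, equality holds for $h=0$. If $\tilde k_D(0,z)=p(0,\sigma)>0$, then by \eqref{eq:balls} Step 2 applies to $v=z/\sigma$, and it gives $F_h(z)=\sigma$. If $\kappa_D(0;v)=1$, Step 2 applies with $\sigma=0$ and gives $F_h'(0)v=1$. This proves (a).

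If $f$ satisfies (1), we have just found an $h$ with $(F_h\circ f)'(0)=1$ or $F_h(f(\sigma))=\sigma$. By the Schwarz Lemma $F_h\circ f=\id_\DD$. By Step 1 this identity is equivalent to the one in (3). Hence (1) implies (3), and (3) implies (2). Clearly (2) implies (1).
\end{proof}

By Corollary~\ref{cor:lempert}, $\tilde k_D$ is the Kobayashi pseudodistance of $D$.

\begin{corollary}\label{cor:balls}
The Kobayashi balls of a $\CC$-convex domain $D$ are $\CC$-convex. If $D$ contains no complex line, they are bounded.
\end{corollary}

\begin{proof}
Let the centre be $0$. The first assertion follows from \eqref{eq:balls} and Lemma~\ref{lem:values}. The second is known, and here is a short proof. For $\xi\in D^*$ the function $\log(1-\xi\cdot z)$ omits $\pm2\pi i$, because if $\xi\cdot z=0$, it is constant on the connected set $D\cap\CC z$. By Schottky's theorem $\xi\cdot z$ is bounded on each ball. If $D$ contains no complex line, then $D^*$ spans $\CC^n$ by linear convexity.
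\end{proof}

\section{Exhaustion by strongly linearly convex domains}

To prove Theorem~\ref{thm:exh} it suffices to put each compact subset of $D$ inside a strongly linearly convex domain $D'\Subset D$ with real analytic boundary. By Corollary~\ref{cor:balls} we may assume in this section that $D\ni0$ is bounded.

We first interpolate between $D$ and the ball $B$, as in Calder\'on's complex method for normed spaces. We then study the resulting domain by affine rescaling in the spirit of Frankel \cite{Fra}. Finally we smooth it with a complex analogue of the Koszul--Vinberg characteristic function.

\subsection{Interpolation with a ball}
Let $S=\{0<\re\lambda<1\}$. We transfer Section~\ref{sec:sep} to $S$ by a conformal mapping, taking for $I$ the arc corresponding to $i\RR\cup\{\pm i\infty\}$. So $\cF$ now consists of the continuous mappings $f:\bar S\cup\{\pm i\infty\}\to D$, holomorphic in $S$, with $f(I)\subset B$. Put
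\[
G_t=\{f(t):f\in\cF\},\qquad0<t<1.
\]
By Lemma~\ref{lem:values} these are $\CC$-convex domains, and $B\subset G_t\subset D$. The class $\cF$ is preserved by the substitutions $\lambda\mapsto a\lambda+ib$ with $0<a\le1$, $b\in\RR$. Hence $G_t$ increases with $t$, and $\{f(\lambda):f\in\cF\}=G_{\re\lambda}$.

Moreover, $\bigcup_tG_t=D$. Indeed, given $z\in D$, take a polynomial mapping $g$ with $g(0)=0$, $g(1)=z$ and $g([0,1])\subset D$. Take a thin open rectangle $\Delta\supset(0,1]$ with $0\in\partial\Delta$ and $g(\bar\Delta)\subset D$. Compose $g$ with a conformal mapping of $S$ onto $\Delta$ which sends $I$ onto a short segment around $0$.

So we may fix $\theta\in(0,1)$ and exhaust $G:=G_\theta$ instead of $D$. Let $\cK$ be the set of $h\in\OO(S,\CC^n)$ with $h(\lambda)\in G^*_{\re\lambda}$ for all $\lambda\in S$. Such mappings satisfy $|h|\le1/r$, and $\cK$ is compact under locally uniform convergence. We have:
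\begin{equation}\label{eq:ext}
\text{for every }z\notin G\text{ there is an }h\in\cK\text{ with }h(\theta)\cdot z=1.
\end{equation}
To see this, take $\eta\in G^*$ with $\eta\cdot z=1$ and let $\theta$ correspond to the centre of $\DD$. Apply Theorem~\ref{thm:sep} with $M=\cA^{n+1}$, $P=(1,0)$ and $\xi=(1,-\eta)$. Then $\Lambda(Q)=Q_0-h\cdot\hat Q$, where $h\in\cK$ and $h(\theta)=\eta$.

\begin{lemma}\label{lem:bd}
Let $z\in\bar G$, $h\in\cK$ and $h(\theta)\cdot z=1$. Then no other point of $\bar G$ satisfies this equation, and $h'(\theta)\cdot z\ne0$.
\end{lemma}

\begin{proof}
Take $f_j\in\cF$ with $f_j(\theta)\to z$ and $f_j\to f$ locally uniformly on $S$. By Hurwitz's theorem $h\cdot f\equiv1$. By the three lines theorem $|f|\le r$ almost everywhere on $i\RR$. Since $|h|\le1/r$, we get $f=r^2\bar h$ almost everywhere on $i\RR$. Hence $h$ determines $f$, and therefore $z=f(\theta)$. By reflection, $f$ and $h$ also extend holomorphically across $i\RR$.

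The function $\lambda\mapsto h(\lambda)\cdot f(0)$ has modulus at most $1$ on $S$ and equals $1$ at $0$. It is not constant, since $f(0)\in\bar B\subset D$ lies in some $G_t$. By Hopf's lemma $h'(0)\cdot f(0)\ne0$, so $h'\cdot f\not\equiv0$.

Since the $G_t$ increase, the functions $(h(\lambda+\eps)\cdot f_j(\lambda)-1)/\eps$ have no zeros for $0<\re\lambda<1-\eps$. Letting $j\to\infty$ and then $\eps\searrow0$, we see from Hurwitz's theorem that $h'\cdot f$ has no zeros in $S$.
\end{proof}

\begin{lemma}\label{lem:fat}
There is a $c>0$ such that if a segment $[a,b]$ lies in $G$, then at least one of the two points $\frac{a+b}2\pm ic(b-a)$ lies in $G$.
\end{lemma}

\begin{proof}
Suppose that for some $c>0$ neither point lies in $G$. We shall bound $c$ from below in terms of $\theta$. Put $u^\pm=\frac12\pm ic$. By \eqref{eq:ext} there are $h^\pm\in\cK$ with $h^\pm(\theta)\cdot(a+u^\pm(b-a))=1$. Take a path \eqref{eq:path} in $\cF$ with $f_0(\theta)=a$ and $f_1(\theta)=b$. For $\lambda\in S$ put
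\[
m_\lambda(u)=\frac{1-h^+(\lambda)\cdot\big((1-u)f_0(\lambda)+uf_1(\lambda)\big)}{1-h^-(\lambda)\cdot\big((1-u)f_0(\lambda)+uf_1(\lambda)\big)}.
\]
This is a M\"obius mapping or a constant. Its numerator and denominator do not vanish on the path $t\mapsto u_t(\lambda)$. Let $\phi(\lambda)$ be the increment of $\log m_\lambda$ along this path. Then $\phi\in\OO(S)$, and it has the following three properties.

First, if $e^{\phi(\lambda)}=1$, then $m_\lambda(0)=m_\lambda(1)$, so $m_\lambda$ is constant and $\phi(\lambda)=0$. Thus $\phi$ takes values in $Y:=\CC\setminus\{\pm2\pi i\}$.

Second, there is an $\eps>0$ such that $f_t(\lambda)\in B$ for all $t$ whenever $\re\lambda<\eps$. For such $\lambda$ the path lies in $\{u:(1-u)f_0(\lambda)+uf_1(\lambda)\in B\}$. The image of this set under $m_\lambda$ is a disc, a half-plane or a point, and it does not contain $0$. So $|\im\phi(\lambda)|<\pi$ for $\re\lambda<\eps$.

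Third, since $G$ is $\CC$-convex, for $\lambda=\theta$ the path may be replaced by $[0,1]$. Hence
\[
\phi(\theta)=\int_0^1\Big(\frac1{u-u^+}-\frac1{u-u^-}\Big)du=4i\arctan\frac1{2c}.
\]

By symmetry $\RR$ is a hyperbolic geodesic of $Y$. So there is a universal covering $\Pi:\{|\im w|<1\}\to Y$ with $\Pi(\RR)=\RR$. Let $\iota$ be the branch of $\Pi^{-1}$ on $\{|\im w|<2\pi\}$ which is real on $\RR$. The maximum principle for bounded harmonic functions gives $|\im\iota(w)|\le|\im w|/2\pi$. Lift $\phi$ to $\tilde\phi\in\OO(S)$ with $\tilde\phi=\iota\circ\phi$ for $\re\lambda<\eps$. Then $|\im\tilde\phi|\le1/2$ there, and $|\im\tilde\phi|<1$ on $S$. So $|\im\tilde\phi(\theta)|\le(1+\theta)/2$.

Thus the hyperbolic distance in $Y$ from $\phi(\theta)$ to $\RR$ is bounded in terms of $\theta$ only. But $4i\arctan\frac1{2c}$ tends to the puncture $2\pi i$ as $c\to0$.
\end{proof}

\subsection{Rescaling}

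\begin{lemma}\label{lem:scale}
Let $G\ni z_j\to z\in\partial G$. After passing to a subsequence, there are invertible matrices $L_j$ with $L_j^{-1}\to0$, and a convex domain $U\ni0$ containing no complex line, such that the domains $U_j=L_j(G-z_j)$ satisfy:
\begin{enumerate}
\item $U_j^*\subset\bar\DD^n$ and $U^*\subset\bar\DD^n$;
\item every compact subset of $U$ lies in $U_j$ for large $j$;
\item every cluster point of a sequence $y_j\in U_j$ lies in $\bar U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose the rows of $L_j$ in $(G-z_j)^*$ so that $|\det L_j|$ is maximal. It is positive because $G$ is bounded. Then $U_j^*$ contains the standard basis vectors, and $U_j^*\subset\bar\DD^n$ by Cramer's rule. By linear convexity $U_j$ contains $\Delta=\{\sum|x_k|<1\}$. In particular the matrices $L_j^{-1}$ are bounded.

Take $h\in\cK$ with $h(\theta)\cdot z=1$. If $L$ is a cluster point of $(L_j^{-1})$, then $z+L\Delta\subset\bar G$, and $h(\theta)\cdot(z+Lx)=1$ on $\Delta$ by Hurwitz's theorem. Lemma~\ref{lem:bd} gives $L=0$.

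We may assume that $U_j^*\to K$ in the Hausdorff metric. Let $U\supset\Delta$ be the component containing $0$ of the open set $\{x:\eta\cdot x\ne1\text{ for all }\eta\in K\}$. Then (1) holds, and (2) follows from the linear convexity of $U_j$. No coordinate takes the value $1$ on $U$, so $U$ contains no complex line.

Let $x\in\partial U$. Then $\eta_j\cdot x\to1$ for some $\eta_j\in U_j^*$, and $x/(\eta_j\cdot x)\notin U_j$. Together with (2) this gives $x_j\in\partial U_j$ with $x_j\to x$. By \eqref{eq:ext} there are $h_j\in\cK$ with $h_j(\theta)\cdot(z_j+L_j^{-1}x_j)=1$. Write $h_j(\theta)\cdot L_j^{-1}y=\eps_j\,\nu_j\cdot y$, where $|\nu_j|=1$ and $0<\eps_j\to0$. From any subsequence we can extract a further one along which $\nu_j\to\nu$ and $h_j\to h_\infty\in\cK$. Then $h_\infty(\theta)\cdot z=1$, so $q:=h_\infty'(\theta)\cdot z\ne0$ by Lemma~\ref{lem:bd}.

If $U_j\ni y_j\to y$ along this subsequence, then
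\[
\frac{h_j(\theta+\eps_j\tau)\cdot(z_j+L_j^{-1}y_j)-1}{\eps_j}\longrightarrow q\tau+\nu\cdot(y-x)
\]
locally uniformly in $\tau\in\CC$. The left-hand side has no zeros with $\re\tau>0$, because there $h_j(\theta+\eps_j\tau)\in G^*$. By Hurwitz's theorem
\begin{equation}\label{eq:half}
\re\big(q^{-1}\nu\cdot(y-x)\big)\ge0.
\end{equation}
This applies to every $y\in U$. So the domain $U$ has a supporting half-space at each boundary point, and therefore it is convex. If a cluster point $y$ as in (3) were outside $\bar U$, we could take $x\in\partial U$ on the open segment from $0$ to $y$. Since \eqref{eq:half} is strict at $0$, it would fail at $y$. This proves (3).
\end{proof}

Let $R=\bigcap_{\eps>0}\eps\bar U$ be the recession cone of $\bar U$. It is a closed convex cone containing no complex line. Call a closed set \emph{thick} if together with any $a,b$ it contains one of the points $\frac{a+b}2\pm ic(b-a)$, where $c$ is from Lemma~\ref{lem:fat}. Thickness is preserved by complex linear isomorphisms, by sections with complex subspaces and by limits in the sense of Kuratowski. By Lemmas~\ref{lem:fat} and~\ref{lem:scale} the set $\bar U$ is thick, and hence so is $R$.

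\begin{lemma}\label{lem:cone}
There is a $y\ne0$ with $R\subsetneq\CC y$. Moreover, the characteristic functions of $U_j^*$ converge almost everywhere to that of $U^*$.
\end{lemma}

\begin{proof}
Suppose that $R$ contains two $\CC$-independent vectors. Intersecting with their span we may assume that $R\subset\CC^2$. Thickness with $a=0$ shows that $R$ has interior points. The complex lines through $0$ which meet the interior of $R$ form a non-empty open subset of $\PP^1$. It is not all of $\PP^1$, since $R$ lies in a real half-space. A line from its boundary, say $\{x_2=0\}$, misses the interior of $R$ but meets $R\setminus\{0\}$.

Let $R_1=\{x_1:(x_1,0)\in R\}$, and let $R_2$ be the closure of the projection of $R$ to the second axis. These are closed convex cones different from $\{0\}$ and from $\CC$. For $R_2$ the reason is that the projection of the interior of $R$ is convex and omits $0$. As $k\to\infty$, the sets $\{(x_1,kx_2):x\in R\}$ converge to $R_1\times R_2$, which is therefore thick. Choose $b_1\in R_1\setminus\{0\}$ and $b_2\in R_2\setminus\{0\}$ with $\im(u/b_1)\ge0$ on $R_1$ and $\im(u/b_2)\le0$ on $R_2$. Neither of the points $(\frac12\pm ic)(b_1,b_2)$ is in $R_1\times R_2$. This contradiction proves the first assertion.

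Regard $\eta\in\CC^n$ as a linear functional and assume that $\eta\cdot y\ne0$. Then $\ker\eta\cap R=\{0\}$, so (see \cite[Theorem 9.1]{Roc})
\begin{equation}\label{eq:rec}
\eta(\bar U)\text{ is closed and its recession cone is }\eta(R)\ne\CC.
\end{equation}
If $1\in\eta(U)$, then $\eta\notin U^*$, and $\eta\notin U_j^*$ for large $j$.

If $1\notin\eta(\bar U)$, then $\eta\in U^*$, and we claim that $\eta\in U_j^*$ for large $j$. Otherwise, along a subsequence, there are $x_j\in U_j$ with $\eta\cdot x_j=1$. By Lemma~\ref{lem:scale}(3) we have $|x_j|\to\infty$, and we may assume that $x_j/|x_j|\to e\in\ker\eta$. The set $U_j\cap\CC x_j$ is connected, so it contains points of every norm between $0$ and $|x_j|$. Hence the convex set $\bar U\cap\CC e$ is unbounded. This contradicts $\ker\eta\cap R=\{0\}$.

The remaining $\eta$ satisfy $1\in\partial(\eta(U))$. On each complex line through $0$ they form a null set, since $\eta(U)$ is convex. So they form a null set in $\CC^n$.
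\end{proof}

\subsection{The volume of the dual complement}
For a domain $\Omega\ni0$ and $x\in\Omega$ put
\begin{equation}\label{eq:Psi}
\Psi_\Omega(x):=\vol\,(\Omega-x)^*=\int_{\Omega^*}|1-\eta\cdot x|^{-2n-2}\,d\vol(\eta).
\end{equation}
The equality holds because $\eta\mapsto\eta/(1-\eta\cdot x)$ maps $\Omega^*$ bijectively onto $(\Omega-x)^*$ and has complex Jacobian $(1-\eta\cdot x)^{-n-1}$. Thus $\Psi_\Omega$ is real analytic. We denote real Hessians by $d^2$.

\begin{lemma}\label{lem:hess}
Let $U$ be as in Lemma~\ref{lem:scale}. Then $\Psi_U(0)>0$. If $v\ne0$ and $d\Psi_U(0)$ vanishes on $\CC v$, then $d^2\Psi_U(0)(v,v)>0$.
\end{lemma}

\begin{proof}
Substituting $\eta=\nu/t$ with $|\nu|=1$ and $t\in\CC$ in \eqref{eq:Psi}, we get
\[
\Psi_U(x)=C_n\int_{|\nu|=1}\psi_\nu(\nu\cdot x)\,d\nu,\qquad
\psi_\nu(u)=\int_{\CC\setminus\nu(U)}\frac{d\vol(t)}{|t-u|^{2n+2}}=\frac1{2n}\int_\TT\frac{|d\omega|}{\rho(u,\omega)^{2n}}.
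\]
Here $C_n>0$, and $\rho(u,\omega)\in(0,\infty]$ is the distance from $u$ to the boundary of the convex domain $\nu(U)$ in the direction $\omega$. All the domains $\nu(U)$ contain a fixed disc about $0$, so we may differentiate under the integral over $\nu$. By \eqref{eq:rec}, $\nu(U)\ne\CC$ whenever $\nu\cdot y\ne0$. So $\Psi_U(0)>0$.

Fix such a $\nu$. If $\rho=\rho(0,\omega)$ is finite, let $N=N(\omega)$ be an outer unit normal to $\nu(U)$ at $\rho\omega$. With $\langle\cdot,\cdot\rangle$ denoting the real scalar product, we have $0<\langle\omega,N\rangle\le1$ and $\rho(u,\omega)\le\rho-\langle u,N\rangle/\langle\omega,N\rangle$. Taking second differences at $0$ we obtain
\[
d^2\psi_\nu(0)(u,u)\ge(2n+1)\int_{\{\rho<\infty\}}\rho^{-2n-2}\langle u,N\rangle^2\,|d\omega|\ge0.
\]
If the left-hand side vanishes for some $u\ne0$, then the locally Lipschitz boundary of $\nu(U)$ is almost everywhere parallel to $u$. It then consists of lines parallel to $u$, and $\RR u\subset\nu(R)$ by \eqref{eq:rec}.

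Now suppose that $v\ne0$ and $d^2\Psi_U(0)(v,v)\le0$. Then $\RR(\nu\cdot v)\subset\nu(R)$ for almost all $\nu$. So $R$ contains a real line. Being thick, it is a half-plane, and we may choose $y$ so that $R=\{ty:\im t\ge0\}$. The quotient $(\nu\cdot v)/(\nu\cdot y)$ is real for almost all $\nu$, so $v\in\RR y$. For $\nu\cdot y\ne0$ the domain $\nu(U)$ is a half-plane with inner normal $i\nu\cdot y$, and $\psi_\nu$ is a positive multiple of the $(-2n)$-th power of the distance to its boundary. Hence $d\Psi_U(0)(iy)<0$, and $d\Psi_U(0)$ does not vanish on $\CC v$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exh}]
Let $z_j\in G$ tend to a boundary point, and pass to a subsequence as in Lemma~\ref{lem:scale}. Then
\[
\Psi_G(z_j+L_j^{-1}x)=|\det L_j|^2\,\Psi_{U_j}(x).
\]
By \eqref{eq:Psi}, Lemma~\ref{lem:cone} and dominated convergence, $\Psi_{U_j}\to\Psi_U$ near $0$ together with all derivatives. Since $|\det L_j|\to\infty$ and $\Psi_U(0)>0$, we get $\Psi_G(z_j)\to\infty$. So $\Psi_G$ is an exhaustion function of $G$.

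Next, for all $z$ outside some compact subset of $G$,
\begin{equation}\label{eq:slc}
v\ne0,\quad d\Psi_G(z)|_{\CC v}=0\quad\Longrightarrow\quad d^2\Psi_G(z)(v,v)>0.
\end{equation}
Otherwise there would be counterexamples $(z_j,v_j)$ with $z_j$ tending to a boundary point. A cluster point of $L_jv_j/|L_jv_j|$ would then contradict Lemma~\ref{lem:hess}.

Every compact subset of $D$ lies in a connected compact subset $Z$ of some $G=G_\theta$. By Sard's theorem $\Psi_G$ has arbitrarily large regular values $t$. For such a large $t$, the component of $\{\Psi_G<t\}$ containing $Z$ is relatively compact in $D$ and has real analytic boundary. It is strongly linearly convex by \eqref{eq:slc}.
\end{proof}

\section{A remark on the tetrablock}\label{sec:E}

To apply Theorem~\ref{thm:main} to a given domain one needs its dual complement. The tetrablock is self-dual (compare the study of its supporting hyperplanes in \cite{Zwo}). Recall from \cite{AWY} that $\bar\EE$ is given by \eqref{eq:E} with $\DD$ in place of $\bar\DD$.

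\begin{prop}
$\EE^*=\{(y_1,y_2,-y_3):y\in\bar\EE\}$.
\end{prop}

\begin{proof}
Testing on the points $(\lambda,\mu,\lambda\mu)\in\EE$, $\lambda,\mu\in\DD$, gives the inclusion ``$\subset$''. For the converse we use Asano's contraction. If $a+b\lambda+c\lambda'+d\lambda\lambda'$ has no zeros in $\DD^2$, then $|d|\le|a|\ne0$ (put $\lambda'=\lambda$), so $a+d\lambda$ has no zeros in $\DD$. Let $z\in\EE$ and $y\in\bar\EE$. Apply this to
\[
(1-z_1\lambda-z_2\mu+z_3\lambda\mu)(1-y_1\lambda'-y_2\mu'+y_3\lambda'\mu'),
\]
first in $(\lambda,\lambda')$ and then in $(\mu,\mu')$. We find that $1+z_1y_1\lambda+z_2y_2\mu+z_3y_3\lambda\mu\ne0$ on $\DD^2$. Now put $\lambda=\mu=-t$, and note that every point of $\EE$ has the form $(tz_1,tz_2,t^2z_3)$ with $z\in\EE$ and $0<t<1$.
\end{proof}

Theorem~\ref{thm:main}, applied to $\EE-f(0)$, now reads as follows.

\begin{corollary}
A mapping $f\in\OO(\DD,\EE)$ is a complex geodesic if and only if there is a bounded $h\in\OO(\DD,\CC^3)$ such that $h(\lambda)\cdot(f(\lambda)-f(0))=\lambda$ on $\DD$ and, for almost all $\zeta\in\TT$, we have $\zeta+h(\zeta)\cdot f(0)\ne0$ and
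\[
\frac{(h_1(\zeta),h_2(\zeta),-h_3(\zeta))}{\zeta+h(\zeta)\cdot f(0)}\in\bar\EE.
\]
\end{corollary}

The geodesics through the origin listed in \cite[Theorem 2]{EZ} are, up to interchanging the first two coordinates,
\[
f(\lambda)=\Big(\omega_1\frac{\phi(\lambda)+C}{1+C},\ \omega_2\lambda\frac{1+C\phi(\lambda)}{1+C},\ \omega_1\omega_2\lambda\phi(\lambda)\Big),
\]
where $\omega_1,\omega_2\in\TT$, $C\in[0,1]$, $\phi\in\OO(\DD,\bar\DD)$ and $\phi(0)=-C$. They correspond to $h(\lambda)=(\bar\omega_1\lambda,\bar\omega_2,-\bar\omega_1\bar\omega_2)$.

\end{document}
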